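# Efficient estimation under minimal smoothness for nonmonotone missing at random data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study estimation of an expectation when the coordinates of a random vector are missing at random in arbitrary, possibly nonmonotone, patterns, and neither the data distribution nor the missingness mechanism is modeled parametrically. Suppose that the density has smoothness $s>0$, the mechanism has smoothness $\alpha>0$, and the largest incomplete pattern has $k$ coordinates. We prove that root-$n$ estimation is possible if and only if $\alpha+s\ge k/2$, and that the semiparametric information bound can be attained uniformly if and only if $\alpha+s>k/2$. The efficient estimator does not use $\alpha$ or $s$. When $s>k/2$, a second estimator is efficient with no assumption on the mechanism beyond positivity. Both are bias-corrected solutions of spline estimating equations, and both exploit the fact that the probability of a complete record is an additive function. The analysis rests on a pointwise bound for the inverse of the information operator.

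## 1. Introduction

The missing at random (MAR) assumption of Rubin [14] underlies most analyses of incomplete data. It allows the probability of seeing a given set of variables to depend on the values of those variables and on nothing else. The sets that are seen are seldom nested. Participants in a longitudinal study skip a visit and come back, and survey respondents leave different items blank. Such missingness is called nonmonotone.

When only one variable can be missing, the limits of root-$n$ inference are well understood. With $k$ covariates, the smoothness indices of the response probability and the outcome regression must add up to at least $k/2$ (Robins *et al.* [13]). Higher-order influence functions give efficient estimators above this threshold; see Robins *et al.* [11] and Liu *et al.* [8], and the related work of Newey and Robins [9].

Much less is known for nonmonotone patterns. Robins, Rotnitzky and Zhao [12] characterized the efficient influence function by an operator equation, which in general has no closed-form solution. Robins and Gill [10] showed that even modeling the mechanism is delicate, and Sun and Tchetgen Tchetgen [15] developed workable parametric models for it. Nonparametric efficiency results are available when the mechanism depends only on variables that are always observed (Chaudhuri and Guilkey [3]) or on none (Berrett [1]). For unrestricted MAR, Chérief-Abdellatif and Näf [5] and Zou *et al.* [18] recently obtained Hellinger rates for the density.

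The established way to pass from such rates to a functional is the doubly robust one-step estimator (van der Laan and Robins [16]), whose remainder is bounded by a product of two nuisance errors. Suppose that there are $d$ variables with an $s$-smooth density, that the mechanism is $\alpha$-smooth, and that the largest incomplete pattern has $k<d$ variables. Even at the optimal rates $n^{-s/(2s+d)}$ and $n^{-\alpha/(2\alpha+k)}$, the product is negligible only when $\alpha s>dk/4$, which forces $\alpha+s>k$. To our knowledge, it has remained open how much smoothness is really needed, and whether nonmonotonicity raises the threshold.

This paper answers both questions. For every family of patterns, the threshold is $\alpha+s=k/2$. Above it, one estimator is efficient for all values of $\alpha$ and $s$. On it, the root-$n$ rate is attainable but uniform efficiency is not. Below it, the root-$n$ rate is lost. If $s>k/2$, the mechanism may even be an arbitrary measurable one that satisfies positivity.

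The starting point is an idea of Cheng, Zhou and Huang [4] for partially linear additive models with clustered data. There too the least favorable direction solves a system of integral equations with no closed form. They replaced the unknown functions by additive splines, obtained efficiency from the resulting estimating equations, and derived the regularity of the least favorable direction from the integral equations themselves. The idea applies here because, under MAR, the probability of a complete record is one minus a sum of functions of at most $k$ variables each. We combine it with a Taylor expansion around a pilot estimate in which each term is estimated without bias. That device comes from Robins *et al.* [11], Koltchinskii and Li [7] and Chang and Kuchibhotla [2]. The lower bound adapts the construction in [13].

Two steps need new arguments. First, the integral equations in [4] are of Fredholm type, whereas overlapping patterns destroy compactness. We invert the information operator by an induction over slices of the sample space. Second, the theory in [4] requires a spline dimension below $\sqrt n$, and the sharp threshold requires a dimension near $n$. Most cells of our grid then contain no complete record, and the empirical measure does not converge in the norm in which the functional is smooth. We show that it suffices for a thinned empirical measure to be bounded in that norm.

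Section 2 describes the model and the estimators. Section 3 gives the conditions, the information bound and the main results. Section 4 compares smoothness requirements numerically. All proofs are in the Appendix.

*Notation.* For $A\subset\{1,\dots,d\}$, write $x_A=(x_j)_{j\in A}$. Let $I_Af$ be the Lebesgue integral of $f$ over the coordinates outside $A$, regarded as a function on $[0,1]^d$. Thus $I_AI_B=I_{A\cap B}$. The full index set is denoted by $\bullet$, and $I_\bullet$ is the identity. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. Constants may depend on $d$ and on the constants in Section 3.1, but not on $n$, the grid size, the expansion order or the particular law.

## 2. The model setup

Let $X\in[0,1]^d$ have density $p$. Fix a family $\mathcal R$ of proper subsets of $\{1,\dots,d\}$, and assume $k=\max_{r\in\mathcal R}|r|\ge1$. Sums and maxima over $r$ run over $\mathcal R$. We observe $n$ independent copies of $O=(R,X_R)$, where $R\in\mathcal R\cup\{\bullet\}$ and

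$$
P(R=r\mid X)=\pi_r(X_r),\qquad P(R=\bullet\mid X)=\pi_\bullet(X)=1-\sum_r\pi_r(X_r). \tag{1}
$$

The law $Q$ of $O$ has component densities

$$
q_\bullet=\pi_\bullet p,\qquad q_r=\pi_rp_r,\qquad\text{where } p_r=I_rp. \tag{2}
$$

The target is $\psi=Eh(X)$, where $h$ is a known Borel function with $|h|\le1$. A measure on the sample space of $O$ is a tuple $\mu=(\mu_\bullet,(\mu_r))$. We regard $\mu_r$ as a measure on the cube by taking its product with Lebesgue measure in the missing coordinates, and we identify measures with their densities.

Divide each axis into $m$ equal intervals, where $m$ is a power of two, and put $K=m^k$. For $A\in\mathcal R\cup\{\bullet\}$, let $\mathbb G_A$ consist of the functions of $x_A$ that are polynomials of degree at most $k$ in each coordinate on every cell. Continuity at the knots is not required. The projection $\Pi_A\mu\in\mathbb G_A$ is defined by $\int g\,\Pi_A\mu\,dx=\int g\,d\mu$ for all $g\in\mathbb G_A$.

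The unknowns are a working mechanism $\tau_r\in\mathbb G_r$, a working density $\rho\in\mathbb G_\bullet$ and bounded Borel functions $b_r(x_r)$. Put

$$
\tau_\bullet=1-\sum_r\tau_r,\qquad \rho_r=I_r\rho,\qquad \Delta=\Big(h-\sum_r\tau_rb_r\Big)\Big/\tau_\bullet .
$$

For a measure $\mu$, consider the estimating equations

$$
\Pi_r\{(\tau_r/\tau_\bullet)\mu_\bullet-\mu_r\}=0,\qquad r\in\mathcal R, \tag{3}
$$

$$
\rho-\Pi_\bullet\Big\{\mu_\bullet+\sum_r(\rho/\rho_r)\mu_r\Big\}=0, \tag{4}
$$

$$
b_r-I_r(\rho\Delta/\rho_r)=0,\qquad r\in\mathcal R. \tag{5}
$$

Equation (3) calibrates the weighted complete records to each incomplete pattern. Equation (4) is a spline version of the self-consistency equation of the EM algorithm. Equation (5) determines the augmentation terms. At the solution, define

$$
T(\mu)=\int\Delta\,d\mu_\bullet+\sum_r\int b_r\,d\mu_r. \tag{6}
$$

We expand $T$ around a pilot. Reserve $n_0=\lfloor n/\log n\rfloor$ observations and label the others $O_1,\dots,O_N$. From the reserved observations, form histogram estimates $\tilde Q=(\tilde q_\bullet,(\tilde q_r))$ with $m_0\asymp n^{1/(4d)}$ intervals per axis, where $m_0$ is a power of two. If $\tilde q_\bullet$ vanishes somewhere, all estimates are set to zero. Otherwise let $\tilde p$ maximize the strictly concave function

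$$
\int\tilde q_\bullet\log\rho+\sum_r\int\tilde q_r\log\rho_r
$$

over densities that are constant on the coarse cells. The first-order condition is

$$
\tilde q_\bullet/\tilde p+\sum_r\tilde q_r/\tilde p_r=1. \tag{7}
$$

Hence $\tilde Q$ has exactly the form (2), with $\tilde\pi_r=\tilde q_r/\tilde p_r$. This observation is due to Gill, van der Laan and Robins [6].

At $\mu=\tilde Q$, equations (3)–(5) are solved by $\tau=\tilde\pi$, $\rho=\tilde p$ and a unique $b$. The Appendix shows that this solution extends analytically to nearby $\mu$, and $T$ always refers to this branch. Let $T_j$ be the $j$th derivative of $T$ at $\tilde Q$ divided by $j!$. It is a symmetric $j$-linear form, found by implicit differentiation. The estimator is

$$
\hat\psi=T(\tilde Q)+\sum_{j=1}^J\binom Nj^{-1}\sum_{i_1<\dots<i_j}T_j[\delta_{O_{i_1}}-\tilde Q,\dots,\delta_{O_{i_j}}-\tilde Q]. \tag{8}
$$

Unless stated otherwise, we take

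$$
K\asymp n/\log^3n,\qquad J=\lceil\log n\rceil. \tag{9}
$$

For a mechanism with no smoothness we use (4) alone. Let $\Pi'_r$ be the projection defined with degree $2k$ in place of $k$, and put $\Lambda\mu=(\Pi_\bullet\mu_\bullet,(\Pi'_r\mu_r))$. With $\mathbb Q$ the empirical measure of the reserved observations, set

$$
\check Q_r=\Pi_r'\mathbb Q_r,\qquad \check\pi_r=\check Q_r/\tilde p_r,\qquad \check Q_\bullet=\Pi_\bullet\Big\{\Big(1-\sum_r\check\pi_r\Big)\tilde p\Big\}.
$$

Then $\rho=\tilde p$ solves (4) at $\mu=\check Q$. Define $\check\psi$ as in (8), using the functional $\check T(\mu)=\int h\,\rho(\mu)$, the expansion point $\check Q$ and the arguments $\Lambda\delta_{O_i}-\check Q$. Like the estimator in [4], it does not require solving an integral equation.

## 3. Theoretical studies of the corrected spline estimators

### 3.1. Regularity conditions

For $s>0$, let $\|f\|_{C^s}$ be the maximum of the sup norms of the derivatives of order less than $s$ and the Hölder constants, with exponent $s-\lceil s\rceil+1$, of the derivatives of order $\lceil s\rceil-1$. Fix $c_0\in(0,1/2)$ and $M>1$.

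**C1.** $c_0\le p\le1/c_0$ and $\pi_\bullet\ge c_0$.

**C2.** (i) $\|p\|_{C^s}\le M$. (ii) $\|\pi_r\|_{C^\alpha}\le M$ for all $r\in\mathcal R$.

Condition C1 asks for positivity of the complete pattern only. The other probabilities may vanish on part or all of the cube. For $\alpha,s>0$, let $\mathcal P(\alpha,s)$ be the set of laws satisfying C1 and C2. Let $\mathcal P(0,s)$ be the set satisfying C1 and C2(i), with arbitrary Borel mechanisms.

**C3.** For some $r_0\in\mathcal R$ with $|r_0|=k$, the function $h$ is not almost everywhere equal to a function of $x_{r_0}$.

Condition C3 is needed only for the lower bounds. It holds, for instance, if $\psi$ is the mean of a variable that is absent from a largest incomplete pattern.

### 3.2. Efficient influence function and information bound

Let $E_rf=I_r(pf)/p_r$ be conditional expectation given $X_r$, and let $E_\bullet$ be the identity. The information operator is

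$$
\mathsf Mf=\pi_\bullet f+\sum_r\pi_rE_rf. \tag{10}
$$

It is self-adjoint on $L_2(p)$ with spectrum in $[c_0,1]$. We need much more than invertibility in $L_2$. Let $\mathcal A$ be the family of all subsets of members of $\mathcal R$.

**Lemma 1.** *Let $p$, $\pi_\bullet$ and $\pi_r(x_r)$ be Borel functions with $c\le p\le1/c$, $c\le\pi_\bullet\le1$ and $0\le\pi_r\le1$. The $\pi$'s need not sum to one. Then $\mathsf M$ is invertible on the bounded Borel functions, and at every point*

$$
|\mathsf M^{-1}f|\le C\Big(|f|+\sum_{A\in\mathcal A}I_A|f|\Big), \tag{11}
$$

*where $C$ depends only on $c$ and $d$.*

In particular, $D=\mathsf M^{-1}h$ is bounded. The least favorable direction is $D-\psi$. The efficient influence function and the information bound in the nonparametric MAR model are

$$
\varphi(O)=(E_RD)(X_R)-\psi,\qquad V=E\varphi^2=\int hDp-\psi^2; \tag{12}
$$

see [12] or van der Vaart [17], Section 25.5.3. The spectral bound on $\mathsf M$ gives $V\ge\operatorname{var}h(X)$. An estimator is *efficient* at a law if

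$$
\hat\psi-\psi=\frac1n\sum_{i=1}^n\varphi(O_i)+o_P(n^{-1/2}), \tag{13}
$$

where the sum is over the whole sample. It is *uniformly efficient* over a class if (13) holds uniformly over that class.

### 3.3. Asymptotic properties

**Theorem 1 (Efficiency and rate).** *Let $\alpha,s>0$.*

*(i) If $\alpha+s>k/2$, then $\hat\psi$ with the choice (9) is uniformly efficient over $\mathcal P(\alpha,s)$. The estimate $\hat V$ obtained by evaluating $V$ at $(\tilde p,\tilde\pi)$ is uniformly consistent.*

*(ii) With $K\asymp n$ and $J=\lceil2d/\min(\alpha,s,1)\rceil$, uniformly over $\mathcal P(\alpha,s)$,*

$$
\hat\psi-\psi=O_P\big(n^{-1/2}+n^{-(\alpha+s)/k}\big).
$$

Since $\varphi$ is uniformly bounded, part (i) gives Wald intervals with uniform asymptotic coverage whenever $h$ is not almost everywhere constant. The next theorem removes all smoothness from the mechanism.

**Theorem 2 (Arbitrary mechanism).** *If $s>k/2$, then $\check\psi-\psi=O_P(n^{-1/2})$ uniformly over $\mathcal P(0,s)$, and $\check\psi$ is efficient at every law in this class.*

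Neither threshold can be lowered.

**Theorem 3 (Necessity).** *Assume C3, let $\alpha\ge0$ and $s>0$, and put $\sigma=(\alpha+s)/k$.*

*(i) If $\sigma<1/2$, there is $c>0$ such that*

$$
\liminf_{n\to\infty}\ \inf_{\psi_n}\ \sup_{\mathcal P(\alpha,s)}P\big(|\psi_n-\psi|\ge c\,n^{-2\sigma/(1+2\sigma)}\big)>0,
$$

*where the infimum is over all estimators.*

*(ii) If $\sigma=1/2$ and $\alpha>0$, no estimator is uniformly efficient over $\mathcal P(\alpha,s)$.*

Theorems 1 and 3 together give the announced characterization.

**Corollary 1.** *Assume C3 and let $\alpha,s>0$. Over $\mathcal P(\alpha,s)$, a uniformly root-$n$ consistent estimator exists if and only if $\alpha+s\ge k/2$. A uniformly efficient estimator exists if and only if $\alpha+s>k/2$.*

The upper bound extends to parameters defined by estimating equations. These include coefficients of marginal regression models with missing responses and covariates.

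**Corollary 2.** *Fix a law in $\mathcal P(\alpha,s)$ with $\alpha,s>0$ and $\alpha+s>k/2$. Let $\beta$ range over a closed cube in $\mathbb R^q$, and let $g(x,\beta)\in\mathbb R^q$ have uniformly bounded derivatives in $\beta$ of orders $0,\dots,q+2$. Suppose that $Eg(X,\beta)$ has a unique zero $\beta_0$, which is interior, with nonsingular Jacobian $\Gamma$. Let $\hat\beta$ minimize the length of the vector obtained by applying (8) to the components of $g(\cdot,\beta)$. Then*

$$
\hat\beta-\beta_0=-\Gamma^{-1}\frac1n\sum_{i=1}^n\varphi_{\beta_0}(O_i)+o_P(n^{-1/2}),
$$

*where $\varphi_\beta$ is given by (12) with $h=g(\cdot,\beta)$. Thus $\hat\beta$ is efficient.*

**Remark 1.** The threshold depends on the patterns only through $k$. It does not depend on their number, their overlaps or the dimension $d$. Monotone dropout with any number of visits is a special case.

**Remark 2.** Below the threshold, the minimax exponent lies between $\sigma$ and $2\sigma/(1+2\sigma)$, and we do not determine it. The corner case $\alpha=0$, $s=k/2$ is also not covered.

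## 4. Numerical comparison

Take $\alpha=s$. The table gives the value that the common smoothness must exceed for efficiency, under the product-rate condition of Section 1 and under Theorem 1.

| $d$ | $k$ | Product-rate condition, $\sqrt{dk}/2$ | Theorem 1, $k/4$ |
|---|---|---|---|
| 2 | 1 | 0.71 | 0.25 |
| 5 | 4 | 2.24 | 1.00 |
| 8 | 7 | 3.74 | 1.75 |
| 10 | 3 | 2.74 | 0.75 |

With $\alpha=s=2$ and all patterns allowed, the first condition covers four variables and the second covers eight. These figures compare asymptotic conditions, and no simulations are reported. Direct evaluation of (8) is expensive when $J$ is large.

## Appendix

In the upper bounds we may assume $\alpha,s\le k+1$, since reducing a larger index to $k+1$ does not change the conclusions. Taylor's theorem on each cell then gives $\|p-\Pi_\bullet p\|_\infty\lesssim m^{-s}$ and $\|\pi_r-\Pi_r\pi_r\|_\infty\lesssim m^{-\alpha}$. Throughout, $n$ is large, so that the fine grid refines the coarse one.

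### A.1. Proof of Lemma 1 (the inverse information operator)

For $A\subset\{1,\dots,d\}$, put

$$
\mathsf M_A=\pi_\bullet+\sum_{r\supset A}\pi_rE_r,\qquad N_A(g)=\big\|I_A|g|^2\big\|_\infty^{1/2},
$$

where inclusion allows equality. Fix the value of $x_A$. On this slice, with weight $p$, each $E_r$ with $r\supset A$ is an orthogonal projection that commutes with multiplication by $\pi_r$. Hence $\mathsf M_A\ge c$ on every slice, and $N_A(g)\lesssim N_A(\mathsf M_Ag)$.

Since $|E_rg|^2\lesssim I_r|g|^2$, we also have $N_A(E_rg)\lesssim N_{A\cap r}(g)$. Therefore

$$
N_A(g)\lesssim\|\mathsf Mg\|_\infty+\sum_{r\not\supset A}N_{A\cap r}(g).
$$

The sum is empty for $A=\emptyset$, and otherwise involves only proper subsets of $A$. Induction on $|A|$ gives $\|g\|_\infty=N_\bullet(g)\lesssim\|\mathsf Mg\|_\infty$.

The same estimate holds for $\pi_\bullet+t\sum_r\pi_rE_r$, uniformly in $t\in[0,1]$. This operator is invertible at $t=0$. A Neumann series extends invertibility in steps of fixed length to $t=1$. Thus $\mathsf M^{-1}$ exists and is bounded in sup norm. Setting some of the $\pi_r$ to zero shows that the same is true of every $\mathsf M_A^{-1}$.

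Now suppose that $|f|\le F$, where $F$ is a bounded function of $x_A$. Since $\mathsf M_A$ commutes with multiplication by $F$, we have $|\mathsf M_A^{-1}f|\lesssim F$. Moreover,

$$
\mathsf M^{-1}f=\mathsf M_A^{-1}f-\sum_{r\not\supset A}\mathsf M^{-1}\big(\pi_rE_r\mathsf M_A^{-1}f\big).
$$

The function in parentheses is bounded by $CI_{A\cap r}F$, which depends only on $x_{A\cap r}$. A second induction on $|A|$ yields

$$
|\mathsf M^{-1}f|\lesssim F+\sum_{B\in\mathcal A,\,B\subset A}I_BF.
$$

Taking $A=\bullet$ and $F=|f|$ proves (11). ∎

### A.2. The pilot estimator

Let $\bar p$ and $\bar\pi_r$ be the averages of $p$ and $\pi_r$ over coarse cells.

**Lemma 2.** *With probability tending to one uniformly over $\mathcal P(0,s)$,*

$$
\|\tilde p-p\|_\infty+\max_r\|\tilde\pi_r-\bar\pi_r\|_\infty\lesssim \eta_0:=m_0^{-\min(s,1)}.
$$

*Proof.* Let $\bar q$ be given by (2) for the pair $(\bar p,\bar\pi)$. Since $\|p-\bar p\|_\infty\lesssim\eta_0$, we have $\|E\tilde q-\bar q\|_\infty\lesssim\eta_0$ for every mechanism. Bernstein's inequality and a union bound over cells give

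$$
\|\tilde q-E\tilde q\|_\infty\lesssim(m_0^d\log n/n_0)^{1/2}\lesssim\eta_0
$$

with probability tending to one.

On this event, put $q^t=(1-t)\bar q+t\tilde q$ for $t\in[0,1]$, and let $p^t$ maximize the corresponding likelihood. By strict concavity, $p^t$ is continuous in $t$, with $p^0=\bar p$ and $p^1=\tilde p$. By (7), $p^t\ge q^t_\bullet\ge c_0^2/2$. Let $\mathsf M^t$ be the operator (10) formed from $p^t$ and $\bar\pi$. Equation (7) for $q^t$ gives the identity

$$
p^t\,\mathsf M^t(\bar p/p^t-1)=\bar q_\bullet-q^t_\bullet+\sum_r(\bar q_r-q_r^t)\,p^t/p_r^t .
$$

As long as $p^t\le2/c_0$, Lemma 1 shows that $\|p^t-\bar p\|_\infty\lesssim\eta_0$. Since $\bar p\le1/c_0$, continuity prevents $\|p^t\|_\infty$ from ever reaching $2/c_0$. The bound therefore holds at $t=1$, and the bound for $\tilde\pi_r=\tilde q_r/\tilde p_r$ follows. ∎

In the proofs of the upper bounds we condition on a pilot that satisfies Lemma 2.

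### A.3. Analytic dependence in two norms

For a function $f$, let $f^\sharp$ equal the supremum of $|f|$ on each fine cell of the cube. For a measure $\mu$ on the cube, let $\mu^\sharp$ equal $m^d|\mu|(c)$ on the cell $c$. In both cases define

$$
\|f\|_w=\int f^\sharp,\qquad \|f\|_*=\max_r\|I_rf^\sharp\|_\infty .
$$

For tuples, add the norms of the components. Then $\|\cdot\|_w\le\|\cdot\|_*$, and $\|\mu\|_w$ is the total variation norm. For a function of $x_r$ with $r\in\mathcal R$, the norm $\|\cdot\|_*$ is the sup norm. We use the elementary bounds

$$
(f\mu)^\sharp\le f^\sharp\mu^\sharp,\quad (fg)^\sharp\le f^\sharp g^\sharp,\quad (I_Af)^\sharp\le I_Af^\sharp,\quad (\Pi_A\mu)^\sharp\lesssim I_A\mu^\sharp. \tag{14}
$$

The last follows by rescaling an orthonormal polynomial basis to each cell, and it holds for $\Pi'_r$ too. By (11) and (14), the operators $E_r$, $\mathsf M^{-1}$ and $\Lambda$ are bounded in both norms.

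Write $\vartheta=(\tau,\rho,b)$, and let $F=(F_1,F_2,F_3)$ denote the left sides of (3)–(5).

**Lemma 3.** *Let $z_0=(\vartheta_0,\mu_0)$ be a real zero of $F$ with $\|z_0\|_*\lesssim1$, at which $\tau_\bullet$ and all $\rho_r$ are bounded below by a positive constant. Suppose that $H=\partial_\vartheta F(z_0)$ has an inverse bounded by a constant in both norms. Then there is a constant $\varepsilon>0$ such that the solution extends to a bounded holomorphic map $\vartheta(\mu)$ on $\|\mu-\mu_0\|_*<\varepsilon$, with $\Delta$ uniformly bounded. For $\tau$ and $\rho$ within $\|\cdot\|_*$-distance $\varepsilon$ of their values at $z_0$,*

$$
\|\tau-\tau(\mu)\|_*\lesssim\|F_1(\tau,\mu)\|_*,\qquad \|\rho-\rho(\mu)\|_*\lesssim\|F_2(\rho,\mu)\|_*. \tag{15}
$$

*The Taylor coefficients of $T$ at $\mu_0$ satisfy, for $j\ge1$,*

$$
|T_j[\nu_1,\dots,\nu_j]|\le C^j\|\nu_1\|_w\prod_{i=2}^j\|\nu_i\|_*. \tag{16}
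$$

*Each $T_j$ is a finite sum of products $\prod_i\int g_i\,d\nu_i$ with bounded Borel $g_i$. The corresponding statements hold for equation (4) alone and the functional $\check T$.*

*Proof.* Allow complex functions and measures. For fixed $m$ the two norms are equivalent, so holomorphy has the same meaning in both.

On a $\|\cdot\|_*$-ball of small constant radius about $z_0$, the functions $\tau_r$, $b_r$, $1/\tau_\bullet$, $1/\rho_r$, $\Delta$ and $\mu_r^\sharp$, for $r\in\mathcal R$, are uniformly bounded, and $F$ is holomorphic. Only $\rho^\sharp$ and $\mu_\bullet^\sharp$ can be large. Before projection or integration, every term in (3)–(6) is a product of bounded factors and at most one of $\rho$ and $\mu_\bullet$. By (14), $\|F\|_*\lesssim1$ on the ball.

Next we show that $F$ and the right side of (6) are Lipschitz on this ball for $\|\cdot\|_w$. Change one factor at a time. If that factor is $\rho$ or $\mu_\bullet$, the remaining factors are bounded. For any other factor, the $\sharp$-envelope of its increment is at most $\sum_re_r(x_r)$, where $e_r\ge0$ and $\int e_r$ is bounded by a multiple of the $\|\cdot\|_w$-distance between the two arguments. This is where the additive form of $\tau_\bullet$ is used. The claim follows because

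$$
\int e_r\rho^\sharp=\int e_rI_r\rho^\sharp\le\|\rho\|_*\int e_r,
$$

and likewise for $\mu_\bullet$.

The derivative $F'(z)$ is therefore bounded in both operator norms on a smaller ball, by Cauchy's estimate for $\|\cdot\|_*$ and by the Lipschitz bound for $\|\cdot\|_w$. Applying Cauchy's estimate to the holomorphic map $z\mapsto F'(z)$ gives

$$
\|F'(z)-F'(z_0)\|\lesssim\|z-z_0\|_*
$$

in both operator norms.

It follows that, on a ball of small constant radius, the map $\vartheta\mapsto\vartheta-H^{-1}F(\vartheta,\mu)$ is a contraction with factor $1/2$ in both norms. It is also Lipschitz in $\mu$ in both norms, so it maps the ball into itself when $\|\mu-\mu_0\|_*<\varepsilon$. Its fixed point is holomorphic, being a uniform limit of iterates, and is Lipschitz in both norms. The $\tau$-component of the contraction involves no unknown but $\tau$, and the $\rho$-component involves none but $\rho$. The contraction estimates for these two components give (15).

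By composition, $T$ is Lipschitz for $\|\cdot\|_w$, so $|T'(\mu)[\nu_1]|\lesssim\|\nu_1\|_w$. Normalize $\|\nu_i\|_*=1$ for $i\ge2$, and apply Cauchy's estimate to $T'(\mu_0+\sum_{i\ge2}t_i\nu_i)[\nu_1]$ on the polydisc $|t_i|\le\varepsilon/j$. Since $j^{j-1}/j!\le e^j$, this proves (16).

Finally, $(\tau,\rho)$ solves a finite-dimensional system in which $\mu$ enters through integrals of bounded Borel functions, and $b$ is a function of $(\tau,\rho)$. Repeated implicit differentiation gives the stated form of $T_j$. The proof for (4) alone is the same. ∎

### A.4. Variance of the correction terms

**Lemma 4.** *Let $T$ be either functional in Lemma 3, and let $L$ be the identity or $\Lambda$. Suppose that $\|LQ-\mu_0\|_*\le\eta$, where $\eta$ is sufficiently small. Let $\hat T$ be the statistic (8) with expansion point $\mu_0$ and arguments $L\delta_{O_i}-\mu_0$. Then*

$$
E\Big\{\hat T-T(LQ)-\frac1N\sum_{i=1}^NT_1[L(\delta_{O_i}-Q)]\Big\}^2\lesssim(C\eta)^{2J+2}+\frac{\eta^2}N+\frac1N\sum_{l=2}^J(Cl)^l\Big(\frac KN\Big)^{l-1}. \tag{17}
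$$

*Under (9), the right side is $o(1/n)$ whenever $\eta\to0$.*

*Proof.* We first construct a random signed measure $\zeta$ such that $\|\zeta\|_*\le C$ always and

$$
E\Big(\int f\,d\zeta\Big)^2\ge\frac1{2K}\int f^2\,dQ \tag{18}
$$

for all real bounded $f$. Draw $K$ independent copies $(X_i',R_i')$ of $(X,R)$, with observed parts $O_i'$, and independent uniform signs $\epsilon_i$. Keep the index $i$ if, for every $r\in\mathcal R$, the cell of $[0,1]^r$ containing $X'_{i,r}$ contains at most $C_1Km^{-|r|}$ of the points $X'_{1,r},\dots,X'_{K,r}$.

Given $(X_i',R_i')$, each of these counts has mean at most $(1+1/c_0)Km^{-|r|}$, because $Km^{-|r|}\ge1$. For a large constant $C_1$, Markov's inequality shows that $i$ is kept with conditional probability at least $1/2$. Put

$$
\zeta=K^{-1}\sum_{i\text{ kept}}\epsilon_i\delta_{O'_i}.
$$

The restriction on the counts bounds $\|\zeta\|_*$, and orthogonality of the signs gives (18).

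Let $e=LQ-\mu_0$ and $T_0=T(\mu_0)$, and define

$$
\Theta_l[\nu_1,\dots,\nu_l]=\sum_{j=l}^J\binom jlT_j[L\nu_1,\dots,L\nu_l,e,\dots,e].
$$

Substituting $L\delta_O-\mu_0=L(\delta_O-Q)+e$ gives $\hat T=\Theta_0+\sum_{l=1}^JU_l$, where $U_l$ is the U-statistic with kernel $\Theta_l[\delta_{o_1}-Q,\dots,\delta_{o_l}-Q]$. By the product form in Lemma 3, these kernels are completely degenerate, so the $U_l$ are orthogonal.

By (16),

$$
|\Theta_0-T(LQ)|\lesssim(C\eta)^{J+1},\qquad |\Theta_1[\nu]-T_1[L\nu]|\lesssim\eta\|\nu\|_w.
$$

These bounds account for the first two terms of (17).

Since $\binom jl\le2^j$ and $\eta$ is small, $\Theta_l$ satisfies (16) with a larger $C$. Let $\zeta_2,\dots,\zeta_l$ be independent copies of $\zeta$. Applying (18) in one argument at a time gives, for every $o_1$,

$$
\int\Theta_l[\delta_{o_1},\dots,\delta_{o_l}]^2\,dQ(o_2)\cdots dQ(o_l)\le(2K)^{l-1}E\,\Theta_l[\delta_{o_1},\zeta_2,\dots,\zeta_l]^2\le C^lK^{l-1}.
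$$

Centering a kernel in each argument does not increase its $L_2$ norm. Hence $EU_l^2\le\binom Nl^{-1}C^lK^{l-1}$, and $\binom Nl\ge(N/l)^l$ proves (17).

Under (9), the sum in (17) is at most $\sum_{l\ge2}Cl(CJK/N)^{l-1}=o(1)$. Also $(C\eta)^{2J+2}=o(1/n)$ when $\eta\to0$. ∎

### A.5. Proof of Theorem 1 (efficiency and rate)

Put $\gamma=\min(\alpha,s,1)$. By Lemma 2 and C2, the quantities $\|\tilde p-p\|_\infty$, $\|\tilde\pi_r-\pi_r\|_\infty$ and $\|Q-\tilde Q\|_*$ are at most $\eta=Cn^{-\gamma/(4d)}$. A tilde marks objects formed from $(\tilde p,\tilde\pi)$. Lemma 1 gives

$$
\|\tilde D-D\|_\infty=\|\tilde{\mathsf M}^{-1}(\mathsf M-\tilde{\mathsf M})D\|_\infty\lesssim\eta. \tag{19}
$$

In particular, $\hat V$ is uniformly consistent.

*The hypotheses of Lemma 3.* At $\mu_0=\tilde Q$, the system is solved by $\tau=\tilde\pi$, $\rho=\tilde p$ and $b_r=\tilde E_r\tilde D$, with $\Delta=\tilde D$. The pilot is constant on fine cells. Thus $\tilde E_r$ maps $\mathbb G_\bullet$ into $\mathbb G_r$, and the injective operator $\tilde{\mathsf M}$ maps the finite-dimensional space $\mathbb G_\bullet$ onto itself.

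The Jacobian $H$ is block triangular, with diagonal blocks

$$
(H_1u)_r=\tilde p_r\Big\{u_r+\tilde\pi_r\tilde E_r\frac{\sum_{r'}u_{r'}}{\tilde\pi_\bullet}\Big\},\qquad H_2v=\tilde p\,\tilde{\mathsf M}(v/\tilde p),\qquad (H_3u)_r=u_r+\tilde E_r\frac{\sum_{r'}\tilde\pi_{r'}u_{r'}}{\tilde\pi_\bullet}.
$$

The equations $H_1u=(\tilde p_rf_r)_r$ and $H_3u=(f_r)_r$ have the respective unique solutions

$$
u_r=f_r-\tilde\pi_r\tilde E_r\tilde{\mathsf M}^{-1}\sum_{r'}f_{r'},\qquad u_r=f_r-\tilde E_r\tilde{\mathsf M}^{-1}\sum_{r'}\tilde\pi_{r'}f_{r'}.
$$

To see this, sum the equations over $r$, after dividing by $\tilde p_r$ in the first case and multiplying by $\tilde\pi_r$ in the second. By Lemma 1, all three blocks have inverses bounded in both norms. The off-diagonal blocks are bounded in both norms, as shown in the first part of the proof of Lemma 3. So Lemma 3 applies.

*The approximation bias.* By (2),

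$$
\Pi_r\{(\pi_r/\pi_\bullet)q_\bullet-q_r\}=0,\qquad p=q_\bullet+\sum_r(p/p_r)q_r.
$$

Substituting the splines $\Pi_r\pi_r$ and $\Pi_\bullet p$ into (3) and (4) at $\mu=Q$ therefore leaves residuals of order $m^{-\alpha}$ and $m^{-s}$, respectively. By (15), the solution at $Q$ satisfies

$$
\|\tau_r-\pi_r\|_\infty\lesssim m^{-\alpha},\qquad \|\rho-p\|_*\lesssim m^{-s}.
$$

We have $h=\tau_\bullet\Delta+\sum_r\tau_rb_r$, and (5) says that $I_r\{\rho(b_r-\Delta)\}=0$. Hence

$$
T(Q)-\psi=\sum_r\int(\pi_r-\tau_r)(b_r-\Delta)\,p=\sum_r\int(\pi_r-\tau_r)(b_r-\Delta)(p-\rho).
$$

It follows that

$$
|T(Q)-\psi|\lesssim K^{-(\alpha+s)/k}. \tag{20}
$$

*The linear term.* At the pilot, the derivatives of the right side of (6) with respect to $b_r$ and $\tau_r$, in a direction $u(x_r)$, are

$$
\int u\tilde\pi_r(\tilde p_r-\tilde p)=0\qquad\text{and}\qquad\int u(\tilde D-\tilde E_r\tilde D)\tilde p=0.
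$$

Therefore $T_1[\delta_O]=(\tilde E_R\tilde D)(X_R)$. By (19), the linear term in (17) differs from $N^{-1}\sum_{i\le N}\varphi(O_i)$ by $O(\eta/\sqrt N)$ in $L_2$. Since $N/n\to1$, that average differs from the full-sample average by $o_P(n^{-1/2})$.

Part (i) now follows from Lemma 4, because (20) is $o(n^{-1/2})$ under (9) when $\alpha+s>k/2$. In part (ii), $J$ is fixed, $K/N$ is bounded and $\eta^{J+1}\lesssim n^{-1/2}$. Thus (17) is $O(1/n)$, and (20) gives the remaining term. ∎

### A.6. Proof of Theorem 2 (arbitrary mechanism)

Let $\mathsf M'$ be the operator (10) formed from $\tilde p$ and the true $\pi$. Let $\mathsf G$ be the restriction of $\Pi_\bullet\mathsf M'$ to $\mathbb G_\bullet$. Since $\tilde p$ is constant on cells, $\Pi_\bullet$ is also the orthogonal projection in $L_2(\tilde p)$. Hence $\mathsf G$ is self-adjoint and $\mathsf G\ge c_0$. We claim that

$$
(\mathsf G^{-1}f)^\sharp\lesssim f^\sharp+\sum_{A\in\mathcal A}I_Af^\sharp,\qquad f\in\mathbb G_\bullet. \tag{21}
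$$

Follow Section A.1, with $g^\sharp$ in place of $|g|$ and $\Pi_\bullet\mathsf M'_A$ in place of $\mathsf M_A$. Replace each slice by a slab on which $x_A$ lies in a fixed cell. The operator $\Pi_\bullet\mathsf M'_A$ acts separately on these slabs and is at least $c_0$ on each. For polynomials on a cell, the sup norm and the normalized $L_2$ norm are equivalent, so $N_A(g)\lesssim N_A(\Pi_\bullet\mathsf M'_Ag)$. Also $\{\Pi_\bullet(\pi_r\tilde E_rg)\}^\sharp\lesssim I_rg^\sharp$. Both inductions now apply, with $F$ constant on slabs, and they give (21).

Put $\eta=(\log n)^{-1/2}$. Bernstein's inequality for the $O(K)$ spline coefficients shows that, with probability tending to one uniformly,

$$
\|\check Q_r-\Pi'_rq_r\|_\infty\lesssim(K\log n/n_0)^{1/2}\lesssim\eta.
$$

Condition on this event too. By Lemma 2, $\|\check\pi_r-\Pi'_r\pi_r\|_\infty\lesssim\eta$. Since $\Pi_\bullet\Pi'_r\pi_r=\Pi_\bullet\pi_r$, it follows that $\|\Lambda Q-\check Q\|_*\lesssim\eta$.

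The Jacobian of (4) at $(\tilde p,\check Q)$ is

$$
v\mapsto v-\Pi_\bullet\sum_r\check\pi_r\{v-\tilde p\,(I_rv)/\tilde p_r\}.
$$

Replacing $\check\pi_r$ by $\Pi'_r\pi_r$ changes this operator by $O(\eta)$ in both norms. Replacing $\Pi'_r\pi_r$ by $\pi_r$ does not change it at all, because a product of two members of $\mathbb G_\bullet$ has degree at most $2k$ in each coordinate. After both replacements the operator is $v\mapsto\tilde p\,\mathsf G(v/\tilde p)$. By (21), Lemmas 3 and 4 apply.

For the bias, note that

$$
F_2(\Pi_\bullet p,\Lambda Q)=\Pi_\bullet\sum_r(p/p_r)(q_r-\Pi'_rq_r)+O(m^{-s}).
$$

The first term would vanish if each $p/p_r$ belonged to $\mathbb G_\bullet$. These ratios are $s$-smooth, so that term is also $O(m^{-s})$. By (15),

$$
|\check T(\Lambda Q)-\psi|\lesssim m^{-s}=o(n^{-1/2}).
$$

For the linear term, put $D_m=\mathsf G^{-1}\Pi_\bullet h$, which is uniformly bounded by (21). Differentiating (4) and using the self-adjointness of $\mathsf G$ gives

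$$
\check T_1[\Lambda\nu]=\int D_m\,d\nu_\bullet+\sum_r\int\tilde E_rD_m\,d\nu_r+O(\eta\|\nu\|_w).
$$

The linear term in (17) is thus a centered average of bounded variables. This proves the uniform root-$n$ rate.

Finally, $D_m$ is the orthogonal projection of $(\mathsf M')^{-1}h$ onto $\mathbb G_\bullet$ for the inner product $\int f\,(\mathsf M'g)\,\tilde p$, whose norm is equivalent to that of $L_2$. As in (19), $(\mathsf M')^{-1}h=D+O(\eta)$ uniformly. Hence

$$
\|D_m-D\|_{L_2}\lesssim\eta+\inf_{g\in\mathbb G_\bullet}\|D-g\|_{L_2}.
$$

The right side tends to zero at each fixed law, which proves (13). ∎

### A.7. Proof of Theorem 3 (necessity)

Here constants may also depend on $h$, and $m$ may be any integer. Write $x=(z,y)$ with $z=x_{r_0}$. By C3, there is a smooth function $\xi$ with

$$
|\xi|\le1,\qquad \int\xi(z,y)\,dy=0,\qquad \int h\xi>0.
$$

Indeed, take a smooth approximation $g$ of $h-I_{r_0}h$ in $L_2$ and rescale $g-I_{r_0}g$.

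Let $B_0\neq0$ be smooth and compactly supported in $(0,1)^k$, with $|B_0|\le1$, and put $B(z)=B_0(mz\bmod1)$. Let $\lambda(z)$ take independent uniform signs on the $K=m^k$ cells, where $K\ge n$. With $a=\varepsilon m^{-\alpha}$ and $b=\varepsilon m^{-s}$, define two priors by

$$
\pi_{r_0}=\tfrac12\mp a\lambda B,\qquad \pi_r=0\ \ (r\ne r_0),\qquad p=1+(b\lambda B\mp2abB^2)\xi .
$$

For a small fixed $\varepsilon$, both are supported in $\mathcal P(\alpha,s)$.

Let $Q_0$ be the law obtained with $a=b=0$. Multiplying out (2) gives $dQ/dQ_0=1+\lambda f_\pm$, where $f_\pm=G\pm A$ and

$$
A=2aB\,(1\{R=\bullet\}-1\{R=r_0\}),\qquad G=b(B-4a^2B^3)\,\xi\,1\{R=\bullet\}.
$$

Given $z$, the variables $A$ and $G$ are centered and orthogonal under $Q_0$. For small $\varepsilon$, $|f_\pm|\le1/2$.

The variable $z$ is uniform under all these laws. Condition on the cell of each observation. Each mixture is then a product over cells. In a cell with $\nu$ observations, its density relative to the conditional law under $Q_0$ is

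$$
\ell_\pm=\tfrac12\prod_i\{1+f_\pm(O_i)\}+\tfrac12\prod_i\{1-f_\pm(O_i)\}=\sum_{|S|\text{ even}}\ \prod_{i\in S}f_\pm(O_i),
$$

and $\ell_\pm\ge2^{-\nu}$. Let $u\lesssim a^2$ and $v\lesssim b^2$ be the second moments of $A$ and $G$ within the cell, so that $u+v\le1$. Products indexed by different sets $S$ are orthogonal. Therefore

$$
\int(\ell_+-\ell_-)^2=2\sum_{j\text{ even}}\binom\nu j\{(u+v)^j-(v-u)^j\}\le4uv\sum_{j\ge2}j\binom\nu j\le uv\,\nu(\nu-1)2^\nu .
$$

The squared Hellinger distance in this cell is thus at most $uv\,\nu(\nu-1)4^\nu$. The count $\nu$ is binomial with parameters $n$ and $1/K$, so $E\{\nu(\nu-1)4^\nu\}\lesssim n^2/K^2$. Summing over cells shows that the mixtures $\mathbb P_\pm$ satisfy

$$
\|\mathbb P_+-\mathbb P_-\|_{TV}\lesssim ab\,n/\sqrt K\lesssim nK^{-1/2-\sigma}. \tag{22}
$$

The periodic function $B^2$ converges weakly to $\int B_0^2$. The variable $b\int\lambda B\xi h$ is centered, with standard deviation $O(bK^{-1/2})$, which is $o(K^{-\sigma})$ for $\sigma\le1/2$. Consequently, under the two priors,

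$$
\psi=\int h\ \mp\ \{c_1+o_P(1)\}K^{-\sigma},\qquad c_1=2\varepsilon^2\int B_0^2\int h\xi>0. \tag{23}
$$

Choose $m$ so that $K/n^{2/(1+2\sigma)}\to t$, where $t>1$ is a large constant. By (22), the total variation distance is eventually at most $Ct^{-1/2-\sigma}\le1/4$. By (23), every estimator then errs by at least $c_1K^{-\sigma}/2$ with probability at least $3/8-o(1)$ under one of the mixtures. This proves (i).

For (ii), let $\sigma=1/2$ and $\alpha>0$. Since $a,b\to0$, Lemma 1 shows that $V$ converges to its value $V_0>0$ at $Q_0$, uniformly over both priors. For a uniformly efficient estimator $\psi_n$, (23) would give

$$
\sqrt n\Big(\psi_n-\int h\Big)\ \xrightarrow{d}\ \operatorname{Normal}(\mp c_1t^{-1/2},V_0)\qquad\text{under }\mathbb P_\pm .
$$

The limiting probabilities of the event $\{\psi_n>\int h\}$ would then differ by at least $c_2t^{-1/2}$, where $c_2>0$ does not depend on $t$. By (22), they differ by at most $C/t$. This is a contradiction for large $t$. ∎

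### A.8. Proof of Corollary 2

Equations (3) and (4) do not involve $h$, and the solution of (5) is linear in $h$. Hence the remainder

$$
W(h)=\hat\psi-\psi-\frac1N\sum_{i\le N}\varphi(O_i)
$$

is a bounded linear functional of $h$. Given a pilot as in Lemma 2, Section A.5 shows that $EW(h)^2\le o(n^{-1})\|h\|_\infty^2$, uniformly in $h$. The Sobolev inequality on the parameter cube gives

$$
E\sup_\beta|W\{g(\cdot,\beta)\}|^2\lesssim\sum_{|j|\le q}\int E|W\{\partial^j_\beta g(\cdot,\beta)\}|^2\,d\beta=o(n^{-1}).
$$

Up to a uniform error $o_P(n^{-1/2})$, the estimating function is therefore the sample mean of $Eg(X,\beta)+\varphi_\beta(O)$. By Lemma 1, this summand has two bounded derivatives in $\beta$. Uniform convergence and uniqueness of the zero give consistency of $\hat\beta$. At the point $\beta_0-\Gamma^{-1}N^{-1}\sum_{i\le N}\varphi_{\beta_0}(O_i)$, the estimating function is $o_P(n^{-1/2})$, so the same is true at the minimizer $\hat\beta$. A Taylor expansion around $\beta_0$ completes the proof. ∎
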